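\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathscr{A}}
\renewcommand{\O}{\mathscr{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\codimAe}{\operatorname{codim}_{\A_e}}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Ext}{Ext}
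\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Derlog}{Derlog}
\DeclareMathOperator{\Pic}{Pic}

\title[The Mond conjecture beyond ICIS]{The Mond conjecture beyond ICIS, and free bifurcation sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(Y,0)\subset(\C^4,0)$ be a hypersurface whose normalisation $f\colon X\to\C^4$ has isolated instability, where $X$ is any smoothable Cohen--Macaulay singularity. We show that the Mond conjecture holds for $f$ up to a defect, which is at least the second Betti number of the Milnor fibre of $X$ and is bounded independently of $f$. We compute the defect when $X$ is Gorenstein or has codimension two. It vanishes for complete intersections and Pfaffian singularities, but in general the inequality is false. The same method shows that the bifurcation set of an $\A$-finite mapping from an $n$-dimensional \textsc{icis} to $\C^{n+1}$ is a free divisor, in every dimension for corank one and in every corank for $n\le2$.
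\end{abstract}

\maketitle

\section{Introduction}

Two basic facts govern the deformations of an isolated hypersurface singularity. The first is that $\mu\ge\tau$, with equality in the weighted homogeneous case. The second, due to K.~Saito \cite{Saito}, is that the discriminant of a versal deformation is a \emph{free divisor}: the vector fields tangent to it form a free module. This paper is about both facts for hypersurfaces $(Y,0)\subset(\C^{n+1},0)$ with non-isolated singularities, whose normalisation $f\colon(X,S)\to(\C^{n+1},0)$ is stable away from the origin.

For such hypersurfaces, $\mu$ is replaced by the image Milnor number $\mu_I$ and $\tau$ by the $\A_e$-codimension. The expected relation was formulated by Mond \cite{Mond} for smooth $X$. It extends to an isolated complete intersection singularity (\textsc{icis}) through the theory of Mond and Montaldi \cite{MoMo}.

\begin{conjecture}[Generalised Mond conjecture]
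Let $X$ be an \textsc{icis} of dimension $n$, with $(n,n+1)$ nice dimensions, and let $f$ be $\A$-finite. Then $\mu_I(X,f)\ge\codimAe(X,f)$, with equality if $Y$ is weighted homogeneous.
\end{conjecture}

For smooth $X$, the cases $n=1,2$ are classical \cite{JS,Mond,Wires}, and Rim\'anyi \cite{Rimanyi} has recently settled mono-germs of corank one for $n=3$. Fern\'andez-Hern\'andez and Nu\~no-Ballesteros \cite{FN} proved the case $n=2$ on an \textsc{icis}, using the Jacobian module of \cite{BNP}. Their purpose was to carry $\mu\ge\tau$ over to hypersurfaces with singular normalisation. However, a normalisation is seldom an \textsc{icis}. De Jong and van Straten \cite{JS} allowed $X$ to be any normal surface, and for surfaces no correction is needed (see Remark \ref{rem:surfaces}). We show that for threefolds a correction appears, and that it comes from $X$.

Fix a stabilisation of $f$. It has an underlying smoothing $\X$ of $X$, with Milnor fibre $X_t$. We define $\codimAe(\X,f)$ by the formula of Mond and Montaldi, with $\tau(X)$ replaced by the dimension of the smoothing component. This changes nothing if $X$ is unobstructed. Let $g$ be a reduced equation of $Y$ and let $K(g)=(J(g)+(g))/J(g)$, which is zero if $Y$ is weighted homogeneous. Given a good resolution $\tilde X\to X$, put
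\[
\nu(\X)=\frac{\chi(X_t)-\chi(\tilde X)}{2}+h^2(\O_{\tilde X})+h^1(\Omega^1_{\tilde X})-h^2(\Omega^1_{\tilde X}).
\]
Finally, $\omega^2$ denotes the tensor square of the canonical module modulo torsion, and $\omega^{[2]}$ its reflexive hull.

\begin{theorem}\label{thm:main}
Let $(X,S)$ be a Cohen--Macaulay isolated singularity of dimension $3$, and let $f\colon(X,S)\to(\C^4,0)$ be finite with isolated instability. For a stabilisation with underlying smoothing $\X$, define the \emph{defect} $\beta$ by
\begin{equation}\label{eq:beta}
\mu_I(\X,f)+\beta=\codimAe(\X,f)+\dim_\C K(g).
\end{equation}
\begin{enumerate}
\item We have $b_2(X_t)\le\beta\le\nu(\X)+\dim_\C\omega_\X^{[2]}/\omega_\X^2$.
\item If each branch of $X$ is Gorenstein or embeds in $\C^5$, then $\beta=\nu(\X)$.
\end{enumerate}
\end{theorem}

Neither the bounds nor $\nu(\X)$ involve $f$. They can often be evaluated.

\begin{corollary}\label{cor:main}
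In the situation of Theorem \ref{thm:main}:
\begin{enumerate}
\item If $X$ is smooth, an \textsc{icis}, or a Gorenstein singularity in $\C^6$, then $\beta=0$. Hence $\mu_I\ge\codimAe$, with equality if $Y$ is weighted homogeneous.
\item If $X$ embeds in $\C^5$, then $\beta=\dim_\C\Lambda^2\omega_X$. Thus $\beta=0$ exactly when $X$ is a complete intersection.
\item If $Y$ is weighted homogeneous and $b_2(X_t)>0$, then $\mu_I<\codimAe$. The condition $b_2(X_t)>0$ holds whenever $X$ is not $\Q$-Gorenstein.
\end{enumerate}
\end{corollary}

We turn to the second fact. The role of the discriminant is played by the \emph{bifurcation set} $\B$, which consists of the parameters of a versal unfolding at which the mapping is unstable. Damon \cite{Damon} proved that $\B$ is free for a large class of germs $\C^n\to\C^p$ with $n\ge p$. His argument needs the discriminant of a stable mapping to be free, and images of stable mappings do not have this property. For $p=n+1$, Gim\'enez Conejero and Nu\~no-Ballesteros \cite{GN} showed that $\B$ is a hypersurface. To our knowledge, the following result is new even for germs $(\C^2,0)\to(\C^3,0)$.

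\begin{theorem}\label{thm:free}
Let $f\colon(X,S)\to(\C^{n+1},0)$ be an unstable $\A$-finite mapping, where $X$ is smooth or an \textsc{icis} of dimension $n\ge1$. Assume that $f$ has corank at most one or that $n\le2$. Then the bifurcation set of any versal unfolding of $(X,f)$ is a free divisor.
\end{theorem}

Both theorems rest on a description, by iterated residues, of the logarithmic forms along the image of a stable mapping. Alternating forms on multiple point spaces go back to Goryunov and Mond \cite{GM}. The idea of replacing freeness by bounds on the projective dimension of logarithmic forms comes from the theory of tame arrangements, see \cite{CDFV}. We make no claim about the defect for $n\ge4$, nor about freeness when $n\ge3$ and the corank is at least two.

\section{Mappings on isolated singularities}\label{sec:prelim}

We refer to \cite{MN} for the theory of stable mappings and to \cite{MoMo,FN} for mappings on \textsc{icis}. As in \cite{FN}, a mapping on an \textsc{icis} has corank at most one if it has an extension with this property. The same is then true of its versal unfolding.

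In this section and in Sections \ref{sec:relation} and \ref{sec:three}, $(X,S)$ is a normal multi-germ of pure dimension $n\in\{2,3\}$ with isolated singularities, and $f\colon(X,S)\to(\C^{n+1},0)$ is finite. We write $X^*=X\setminus S$.

\begin{definition}
The mapping $f$ has \emph{isolated instability} if $f\colon X^*\to\C^{n+1}\setminus\{0\}$ has only stable multi-germs. A \emph{stabilisation} consists of a smoothing $t\colon(\X,S)\to(\C,0)$ of $X$ and an extension $F=(f_t,t)\colon\X\to\C^{n+1}\times\C$ of $f$, such that $f_t$ has only stable multi-germs for $t\ne0$.
\end{definition}

Assume that $f$ has isolated instability and fix a stabilisation. Let $\Y$ be the image of $F$ and let $G(y,t)=g_t(y)$ be a reduced equation of $\Y$. Then $f$ and $F$ are the normalisations of $Y$ and $\Y$.

At each point of $\Y\setminus\{0\}$, the germ of $F$ is a trivial unfolding of a stable germ. We refer to this as \emph{local triviality}. It implies that $g=g_0$ is reduced. Since $n\le3$, these stable germs have corank at most one and are weighted homogeneous. Hence, at each point of $\Y\setminus\{0\}$ there is a vector field
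\begin{equation}\label{eq:euler}
\epsilon=\textstyle\sum_i a_i(y,t)\,\partial/\partial y_i\qquad\text{with}\qquad\epsilon(G)=G.
\end{equation}

Local triviality also allows us to apply Siersma's theorem, exactly as for smooth $X$.

\begin{theorem}[\cite{Siersma,Mond}]\label{thm:siersma}
In a Milnor ball, and for small $t\ne0$, the image $Y_t$ of $f_t$ has the homotopy type of a bouquet of $n$-spheres. Their number is
\[
\mu_I(\X,f)=\sum_{y\notin Y_t}\mu(g_t;y).
\]
\end{theorem}

Let $d(\X)$ be the dimension of the component of the miniversal base of $X$ on which the smoothing takes place, summed over the points of $S$.

\begin{definition}
The \emph{$\A_e$-codimension} of $f$ along $\X$ is
\[
\codimAe(\X,f)=\dim_\C T^1_f+d(\X),\qquad T^1_f=\frac{\theta(f)}{tf(\theta_X)+\omega f(\theta_{n+1})}.
\]
\end{definition}

If $X$ is unobstructed, then $d(\X)=\tau(X)$ and this is the usual codimension. That is the case in parts (1) and (2) of Corollary \ref{cor:main}. In general we use the following theorem, conjectured by Wahl \cite{Wahl}. Here $\theta_{\X/\C}$ denotes the vector fields on $\X$ which annihilate $t$.

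\begin{theorem}[Greuel--Looijenga \cite{GL}]\label{thm:GL}
The cokernel of the injection $\theta_{\X/\C}/t\,\theta_{\X/\C}\to\theta_X$ has dimension $d(\X)$.
\end{theorem}

\section{Logarithmic forms along the image of a stable mapping}\label{sec:log}

Let $\phi\colon Z\to W$ be finite and generically one-to-one, with $Z$ normal, $W$ smooth and $\dim W=\dim Z+1$. Let $h$ be a reduced equation of its image $H$, and put $B=\phi_*\O_Z$. Sheaves on spaces finite over $W$ are regarded as $\O_W$-modules. In this section, projective dimensions, $\Ext$, and symmetric and exterior powers are taken over $\O_W$.

Let $L^j=\Omega^j_W(\log H)$ be the sheaf of forms $\alpha$ such that $h\alpha$ and $dh\wedge\alpha$ are holomorphic. These sheaves are reflexive. They are closed under exterior products and under contraction with $\Derlog H$. The residue of $\alpha\in L^j$ is a meromorphic $(j-1)$-form on $Z$, which is zero exactly when $\alpha$ is holomorphic \cite{Saito}. We denote by $N\subset L^2$ the subsheaf of forms whose residue is holomorphic on $Z$.

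\begin{lemma}\label{lem:res}
Let $\phi$ be stable. Then every residue is logarithmic along the double point hypersurface of $Z$, and every section of $\phi_*\Omega_Z^{j-1}$ is locally a residue. In particular, there are exact sequences
\begin{equation}\label{eq:res}
0\to\Omega^1_W\to L^1\to B\to0,\qquad 0\to\Omega^2_W\to N\to\phi_*\Omega^1_Z\to0,
\end{equation}
and $L^1$ and $N$ have projective dimension at most one.
\end{lemma}

\begin{proof}
The first assertion is clear where $H$ has normal crossings. This covers the complement of a subset of codimension two in $Z$, so the assertion holds everywhere by reflexivity.

For forms of top degree, the second assertion is the inclusion $\phi_*\omega_Z\subset\omega_H$. In general, let $\eta\in\phi_*\Omega_Z^{j-1}$ and take coordinates $y$ on $W$. For each multi-index $I$ of length $\dim W-j$, choose a logarithmic form $\alpha_I$ of top degree with residue $\eta\wedge\phi^*dy_I$. Define $\alpha\in h^{-1}\Omega^j_W$ by $\alpha\wedge dy_I=\alpha_I$ for all $I$. Near a smooth point of $H$ there is a logarithmic form $\alpha'$ with residue $\eta$. All the forms $(\alpha-\alpha')\wedge dy_I$ are holomorphic, and so $\alpha-\alpha'$ is holomorphic. Therefore $\alpha\in L^j$ and $\res\alpha=\eta$.
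\end{proof}

Suppose now that $\phi$ is stable of corank at most one. Let $D^k\subset Z^k$ be its $k$-th multiple point space, with $D^0=W$ and $D^1=Z$. We use the following standard facts \cite{MaMo,MN}. The space $D^k$ is empty or smooth of dimension $\dim W-k$. Its general points lie over normal crossings of $k$ branches. The projection $D^{k+1}\to D^k$ is again stable, and its double point hypersurface is the image of $D^{k+2}$.

\begin{proposition}\label{prop:corank1}
If $\phi$ is stable of corank at most one, then $L^j$ has a filtration whose graded pieces are the sheaves $(\Omega^{j-k}_{D^k})^{\rm alt}$ of $S_k$-alternating forms, for $0\le k\le j$. In particular, $\pd L^j\le j$.
\end{proposition}

\begin{proof}
We apply Lemma \ref{lem:res} to the successive projections. For $\alpha\in L^j$, we obtain an iterated residue $\res^k\alpha$ on $D^k$, which is logarithmic along the image of $D^{k+1}$. It is alternating, as one checks over the normal crossings. Let $L^j_k$ be the kernel of $\res^{k+1}$, so that $L^j_0=\Omega^j_W$ and $L^j_j=L^j$. Then $\res^k$ embeds $L^j_k/L^j_{k-1}$ in $(\Omega^{j-k}_{D^k})^{\rm alt}$.

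Since $D^k$ is a closed subspace of $Z\times_W\dots\times_WZ$, its holomorphic forms are sums of products $\eta=p_1^*\eta_1\wedge\dots\wedge p_k^*\eta_k$, with $\eta_i$ holomorphic on $Z$. Choose logarithmic forms $\alpha_i$ with $\res\alpha_i=\eta_i$, and put $\alpha=\alpha_1\wedge\dots\wedge\alpha_k$. Computing over the normal crossings, we find
\[
\res^{k+1}\alpha=0,\qquad\res^k\alpha=\pm\sum_{\sigma\in S_k}\operatorname{sgn}(\sigma)\,\sigma^*\eta.
\]
Hence the embedding is onto. Finally, $(\Omega^{j-k}_{D^k})^{\rm alt}$ is a direct summand of a Cohen--Macaulay module of codimension $k$, so its projective dimension is at most $k$.
\end{proof}

For $2$-forms we can dispense with multiple point spaces. This is what will give access to higher corank and to singular sources.

\begin{lemma}\label{lem:wedge}
Let $Z$ be normal and Cohen--Macaulay, with canonical module $\omega$. Then $\Ext^3(\Lambda^2B,\O_W)\cong\omega^{[2]}/\omega^2$. If $\omega^2$ is Cohen--Macaulay, then $\Lambda^2B$ is zero or Cohen--Macaulay of codimension two.
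\end{lemma}

\begin{proof}
Write $e^i(M)=\Ext^i(M,\O_W)$. Take a free resolution $0\to E_1\to E_0\to\omega\to0$. Its dual resolves $B$. The complex
\begin{equation}\label{eq:sym}
0\to\Lambda^2E_1\to E_1\otimes E_0\to S^2E_0
\end{equation}
is a direct summand of $E_\bullet\otimes E_\bullet$. Hence its second homology is zero, and its first homology embeds in $\operatorname{Tor}_1(\omega,\omega)\subset E_1\otimes\omega$. The first homology vanishes at the smooth points of $H$, where we may take $E_0$ and $E_1$ of rank one. As $\omega$ is torsion-free on $H$, it vanishes everywhere. So \eqref{eq:sym} resolves $M=S^2\omega$, and dualising gives $e^2(M)=\Lambda^2B$.

The kernel $M'$ of the surjection $M\to\omega^2$ is supported in codimension at least two. Thus $e^1(M)=e^1(\omega^2)=\operatorname{Hom}_B(\omega^2,\omega)$, and $e^1(e^1(M))=\omega^{[2]}$. Since $e^i(M)=0$ for $i\ne1,2$, biduality gives an exact sequence
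\[
M\to e^1(e^1(M))\to e^3(e^2(M))\to0.
\]
This proves the first assertion. If $\omega^2$ is Cohen--Macaulay, then $\pd\omega^2=1$. Hence $\pd M'\le2$, so $M'$ is zero or perfect of codimension two. The same is then true of $e^2(M')=e^2(M)=\Lambda^2B$.
\end{proof}

\begin{proposition}\label{prop:two}
For a stable mapping $\phi$ of any corank there is an exact sequence
\begin{equation}\label{eq:two}
0\to N\to L^2\to\Lambda^2B\to0,
\end{equation}
in which $\alpha_1\wedge\alpha_2\mapsto\res\alpha_1\wedge\res\alpha_2$ for $\alpha_i\in L^1$. In particular, $\pd L^2\le2$.
\end{proposition}

\begin{proof}
Since $\Omega^1_W\wedge L^1\subset N$, the exterior product induces a map $\Lambda^2B\to L^2/N$. It is an isomorphism at ordinary double points. By Lemma \ref{lem:wedge}, $\Lambda^2B$ has no embedded primes, so the map is injective. Therefore $L'=N+L^1\wedge L^1$ satisfies $\pd L'\le2$.

The proof of Proposition \ref{prop:corank1} shows that $L'=L^2$ wherever the corank is at most one, that is, outside a subset of codimension seven. At a minimal prime of $L^2/L'$, the module $L'$ would have depth one, because $L^2$ is torsion-free. Such a prime would have height at most three. Hence $L'=L^2$.
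\end{proof}

\section{Freeness of the bifurcation set}

Let $(X,f)$ be as in Theorem \ref{thm:free}, and let $\phi\colon Z\to W=\C^{n+1}\times\C^r$ be a versal unfolding. Then $Z$ is smooth and $\phi$ is stable. We keep the notation of Section \ref{sec:log}. Let $u_1,\dots,u_r$ be the parameters and put
\[
T=\coker\big(\Derlog H\to\O_W^r\big),\qquad\xi\mapsto(\xi(u_1),\dots,\xi(u_r)).
\]
By Damon's theorem, in the form given in \cite{MoMo}, the restriction of $T$ to $\C^{n+1}\times\{u\}$ is the sum of the spaces of first order deformations of the germs of $(X_u,f_u)$. Thus its support $\Sigma$ is the set of unstable points. It is finite over $\C^r$ with image $\B$. Since stabilisations exist, $\Sigma$ has codimension at least $n+2$ in $W$. Versality means that the natural map $\theta_r\to T$ is onto. Its kernel $\mathcal L$ consists of the vector fields which lift to $\Derlog H$, and these are tangent to $\B$.

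\begin{proposition}\label{prop:T}
The module $T$ is Cohen--Macaulay of dimension $r-1$. Hence $\B$ is a hypersurface and $\mathcal L$ is a free $\O_r$-module.
\end{proposition}

\begin{proof}
Let $V$ be the vector space spanned by $du_1,\dots,du_r$. Consider the complex $C_\bullet$, in degrees $n+2,\dots,0$, given by
\[
0\to S^nV\otimes L^0\to S^{n-1}V\otimes L^1\to\dots\to L^n\to L^{n+r}\to V^*\otimes L^{n+r+1}.
\]
The maps up to $L^n$ are the Koszul differentials. The next is the product with $du_1\wedge\dots\wedge du_r$, and the last sends $\gamma$ to $(v\mapsto v\wedge\gamma)$. Contraction with a generator of $L^{n+r+1}$ identifies $\Derlog H$ with $L^{n+r}$, so $H_0(C_\bullet)=T$.

Outside $\Sigma$, the pair $(W,H)$ is locally a product over $\C^r$. There we have $L^j=\bigoplus_i\Lambda^iV\otimes A^{j-i}$, where $A^\bullet$ denotes the logarithmic forms along the fibres. Exactness of the Koszul complex $S^\bullet V\otimes\Lambda^\bullet V$ in positive total degree shows that the part of $C_\bullet$ ending in $L^n$ resolves $A^n$. The last map is onto, with kernel $\Lambda^rV\otimes A^n$. So $C_\bullet$ is exact outside $\Sigma$.

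By Lemma \ref{lem:res} and Propositions \ref{prop:corank1} and \ref{prop:two}, we have $\pd L^j\le j$ for $j\le n$. Stability gives an exact sequence
\[
0\to\Derlog H\to\theta_Z\oplus\theta_W\to\theta(\phi)\to0,
\]
so $\pd L^{n+r}\le1$. Hence $\pd C_i\le n+2-i$ for all $i$. At any prime of height at least $n+2$, the module $C_i$ therefore has depth at least $i$. By the acyclicity lemma of Peskine and Szpiro, $C_\bullet$ resolves $T$. It follows that $\pd T\le n+2$, which proves the first assertion. As an $\O_r$-module, $T$ then has projective dimension one, and the rest follows.
\end{proof}

To compare $\mathcal L$ with $\Derlog\B$, we use a version of Damon's Morse-type singularities \cite{Damon}. Let $\psi$ be a stable multi-germ with target $(\C^c,0)$ and image $H_0$. Assume that $\psi$ is minimal, that is, not a trivial unfolding, and that $c\le n+2$. Let $q$ be a submersion on $(\C^c\times\C^{n+2-c},0)$ such that
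\begin{equation}\label{eq:morse}
\{\xi(q):\xi\in\Derlog(H_0\times\C^{n+2-c})\}=\m.
\end{equation}
We say that the pull-back of $\psi$ to $\{q=0\}$ is of \emph{Morse type}. Its unfolding by the levels $\{q=u_1\}$ has $T=\C$. So this unfolding is versal, and its module $\mathcal L$ is generated by $u_1\partial/\partial u_1$.

\begin{lemma}\label{lem:morse}
Let $\psi$ be as above and of corank at most one. If $\gamma\colon(\C^{n+1},0)\to(\C^c,0)$ is not a submersion, then it has arbitrarily small perturbations, fixing the origin, by which the pull-back of $\psi$ is of Morse type.
\end{lemma}

\begin{proof}
We first find one function satisfying \eqref{eq:morse}. For $k\ge1$, the germ
\[
(a,b,x)\mapsto\Big(a,\,b,\,x^{k+1}+\sum_{i=1}^{k-1}a_ix^i,\,x^{k+2}+\sum_{i=1}^{k-1}b_ix^i\Big)
\]
has $\A_e$-codimension one \cite{CMW}. Adding $\ell x^k$ to its last component gives a versal unfolding, which is the minimal stable mono-germ of multiplicity $k+1$. Hence $\ell$ and its derivatives along logarithmic fields generate $\m$. The Euler field shows that the derivatives alone suffice. For $k=0$ the image is a point in a line, and we take for $\ell$ a coordinate. A minimal stable multi-germ is formed from such mono-germs, placed in independent groups of variables. We take for $q$ the sum of their functions $\ell$ and of a non-degenerate quadratic form on $\C^{n+2-c}$.

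Among the functions whose differential at $0$ vanishes on $\C^{n+2-c}$, condition \eqref{eq:morse} is Zariski open in the $2$-jet. We have just seen that it is non-empty, so it is dense. Now perturb $\gamma$ so that it has rank exactly $c-1$. Adding $n+2-c$ components, we turn $\gamma$ into an embedding onto a smooth hypersurface $\{q=0\}$, where $dq(0)$ vanishes on $\C^{n+2-c}$. A small perturbation of $q$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Since $\mathcal L$ is free and $\Derlog\B$ is torsion-free, the support of $\Derlog\B/\mathcal L$ is a union of components of $\B$. It is enough to find, on each component $\B'$, one point where the two modules agree.

Take a general $u\in\B'$. As $\dim\B'=r-1$, the fibre over $u$ misses any given analytic subset of $W$ of codimension greater than $n+2$. In particular, if $n\le2$ it misses the locus of corank at least two. Therefore each unstable germ of $f_u$ is a pull-back as in Lemma \ref{lem:morse}.

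The map $\theta_r\to T$ remains onto at nearby parameters, so the unstable germs can be deformed versally and independently within the unfolding. We first move $u$ so that a germ of Morse type appears. We then move it again, keeping this germ and stabilising all the others. The new parameter still lies on $\B'$, because no other component passes through $u$. There, the unfolding is a trivial extension of the one-parameter unfolding described above. In suitable coordinates, $\B=\{u_1=0\}$ and
\[
\mathcal L=\langle u_1\partial/\partial u_1,\partial/\partial u_2,\dots,\partial/\partial u_r\rangle=\Derlog\B.\qedhere
\]
\end{proof}

\section{Relation between the defect and the relative Jacobian algebra}\label{sec:relation}

We return to the setting of Section \ref{sec:prelim}, and define $\beta$ by \eqref{eq:beta}. Write $\O=\O_{n+2}$ and
\[
P=\O/J_y(G),\qquad J_y(G)=\langle\partial G/\partial y_1,\dots,\partial G/\partial y_{n+1}\rangle.
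\]
For a module $M$, let $M[t]$ be the kernel of multiplication by $t$. If $M$ has finite length, then $\dim M[t]=\dim M/tM$.

The next result plays the role of the Cohen--Macaulay criterion of \cite{BNP,FN}. It does not use a stable unfolding, which exists only when $X$ is an \textsc{icis}.

\begin{theorem}\label{thm:relation}
The module $P[t]$ has finite length, and $\beta=\dim_\C P[t]$.
\end{theorem}

\begin{proof}
By \eqref{eq:euler}, the submodule $GP\subset P$ vanishes along $\Y\setminus\{0\}$. Since $g$ has no critical points outside $Y$, the support of $GP$ meets $\{t=0\}$ at most at the origin. So $GP$ is finite over $\C\{t\}$. Outside $\Y$ it equals $P$, and Theorem \ref{thm:siersma} shows that its rank is $\mu_I$. That is,
\[
\mu_I=\dim GP/tGP-\dim(GP)[t].
\]
By local triviality, $(P/GP)[t]$ has finite length. The image of $GP$ in $P/tP$ is $K(g)$, so the snake lemma gives an exact sequence
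\[
0\to(GP)[t]\to P[t]\to(P/GP)[t]\to GP/tGP\to K(g)\to0.
\]
Hence $\mu_I+\dim P[t]=\dim(P/GP)[t]+\dim K(g)$. It remains to prove that $\dim(P/GP)[t]=\codimAe(\X,f)$.

If $a$ is a map between modules without $t$-torsion and $\bar a$ is its reduction modulo $t$, there is an exact sequence
\begin{equation}\label{eq:snake}
0\to\ker a/t\ker a\to\ker\bar a\to(\coker a)[t]\to0.
\end{equation}
Let $\theta_y=\bigoplus_i\O\,\partial/\partial y_i$, and let $\mathcal D\subset\theta_y$ consist of the fields tangent to $\Y$. Applying \eqref{eq:snake} to $\theta_y\to\O_\Y$, $\xi\mapsto\xi(G)$, we see that $\mathcal D/t\mathcal D$ has codimension $\dim(P/GP)[t]$ in $\Derlog Y$.

We compute this codimension in a second way. Consider
\[
a\colon\theta_{\X/\C}\oplus\theta_y\to\O_\X^{n+1},\qquad a(\xi,\eta)=df_t\circ\xi-\eta\circ F,
\]
and the analogous map $a_0\colon\theta_X\oplus\theta_{n+1}\to\theta(f)$. Vector fields lift uniquely to the normalisation, by Seidenberg's theorem. Therefore $\ker a=\mathcal D$ and $\ker a_0=\Derlog Y$. The module $Q=\coker a$ has finite length, by stability away from the origin. Comparing $\bar a$ with $a_0$ by means of Theorem \ref{thm:GL}, we get an exact sequence
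\[
0\to\ker\bar a\to\Derlog Y\to\C^{d(\X)}\to Q/tQ\to T^1_f\to0.
\]
Together with \eqref{eq:snake}, this shows that the codimension of $\mathcal D/t\mathcal D$ is
\[
\dim Q[t]+d(\X)-\dim Q/tQ+\dim T^1_f=\codimAe(\X,f).\qedhere
\]
\end{proof}

\section{Computation of the defect for \texorpdfstring{$n=3$}{n=3}}\label{sec:three}

From now on $n=3$ and $X$ is Cohen--Macaulay. Put $U=\C^5\setminus\{0\}$, $\X^*=\X\setminus S$ and $B=F_*\O_\X$. Cohomology is taken on small punctured neighbourhoods.

We use two facts about a coherent sheaf $M$ on $(\C^m,0)$, for which see \cite{BS}. The local cohomology $H^i_{\{0\}}(M)$ vanishes when $i$ is less than the depth of $M$. It is dual to $\Ext^{m-i}(M,\O_m)$ whenever the latter has finite length. In particular,
\begin{equation}\label{eq:vanish}
H^i(U,\O)=0\quad(1\le i\le3),\qquad H^i(U,B)=0\quad(1\le i\le2).
\end{equation}

Let $\mathcal H=H^0_{\{0\}}(P)$. This module has finite length and contains $P[t]$, so $\beta=\dim\mathcal H/t\mathcal H$ by Theorem \ref{thm:relation}. We compare it with the module
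\[
\mathcal H_\X=H^1(\X^*,\Omega^1_{\X/\C}),
\]
which also has finite length and does not depend on $f$.

\begin{proposition}\label{prop:sequence}
There is an exact sequence of $\O$-modules
\[
\mathcal H_\X\xrightarrow{\ \iota\ }\mathcal H\to(\omega_\X^{[2]}/\omega_\X^2)^*.
\]
If $\omega_\X^2$ is Cohen--Macaulay, then $\iota$ is an isomorphism.
\end{proposition}

\begin{proof}
Let $A^j$ be the sheaf of forms $\alpha$ in $dy_1,\dots,dy_4$ such that $G\alpha$ and $d_yG\wedge\alpha$ are holomorphic. By local triviality, the sequences \eqref{eq:res} and \eqref{eq:two} hold on $U$ for these relative forms. We again write $N\subset A^2$ for the forms with holomorphic residue. From \eqref{eq:res} and \eqref{eq:vanish} we obtain
\[
H^1(U,A^1)=H^2(U,A^1)=0,\qquad H^1(U,N)\cong\mathcal H_\X.
\]

Let $\mathcal D_0\subset\theta_y$ consist of the fields which annihilate $G$. The exact sequence $0\to\mathcal D_0\to\theta_y\to\O\to P\to0$ gives $\mathcal H\cong H^1(U,\mathcal D_0)$. Put $\lambda=d_yG/G$. Contraction with $dy_1\wedge\dots\wedge dy_4/G$ identifies $\mathcal D_0$ with the kernel of $\lambda\wedge\colon A^3\to A^4$. We claim that
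\[
0\to\O\xrightarrow{\lambda\wedge}A^1\xrightarrow{\lambda\wedge}A^2\xrightarrow{\lambda\wedge}\mathcal D_0\to0
\]
is exact on $U$. Along $\Y\setminus\{0\}$, contraction with the field $\epsilon$ of \eqref{eq:euler} is a contracting homotopy for $(A^\bullet,\lambda\wedge)$. Outside $\Y$, this is the Koszul complex of the four functions $\partial G/\partial y_i$, whose common zero set there has dimension at most one. This proves the claim.

The sheaf $A^1/\O\lambda$ has no cohomology on $U$ in degrees $1$ and $2$. Hence $\mathcal H\cong H^1(U,A^2)$, and \eqref{eq:two} yields an exact sequence
\[
H^0(U,A^2)\to H^0(U,\Lambda^2B)\to\mathcal H_\X\xrightarrow{\iota}\mathcal H\to H^1(U,\Lambda^2B).
\]
By Lemma \ref{lem:wedge}, the last term is dual to $\omega_\X^{[2]}/\omega_\X^2$.

If $\omega_\X^2$ is Cohen--Macaulay, then $\Lambda^2B$ has depth at least three. So the last term is zero, and every section of $\Lambda^2B$ over $U$ is a sum of elements $b_1\wedge b_2$ with $b_i\in\O_\X$. By \eqref{eq:res} and \eqref{eq:vanish}, each $b_i$ is the residue of some $\alpha_i\in H^0(U,A^1)$. Then $\alpha_1\wedge\alpha_2$ maps to $b_1\wedge b_2$. Thus the first map is onto and $\iota$ is bijective.
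\end{proof}

\begin{remark}\label{rem:surfaces}
For $n=2$, the corresponding sequence is $0\to\O\to A^1\to\mathcal D_0\to0$ on $\C^4\setminus\{0\}$. It gives $\beta=0$ for every normal surface $X$, in agreement with \cite{JS,FN}.
\end{remark}

We evaluate $\mathcal H_\X$ by Wahl's method of globalising the smoothing \cite{Wahl}.

\begin{proposition}\label{prop:nu}
We have $\dim_\C\mathcal H_\X/t\mathcal H_\X=\nu(\X)$.
\end{proposition}

\begin{proof}
We may assume that $S$ is one point. By \cite[Appendix]{Looijenga}, $\X$ is the germ of a flat projective family $\mathcal V\to(\C,0)$ which is smooth away from $S$. Let $\mathcal F$ be the reflexive hull of $\Omega^1_{\mathcal V/\C}$, which is flat over $\C$. Let $\mathcal F_0$ be the reflexive hull of $\Omega^1_{V_0}$. The cohomology sequence of
\[
0\to\Omega^1_{\X/\C}\xrightarrow{t}\Omega^1_{\X/\C}\to\Omega^1_X\to0
\]
on $\X^*$ shows that $\mathcal F/t\mathcal F$ embeds in $\mathcal F_0$ with cokernel $\mathcal H_\X[t]$. So the number we want is $\chi(\mathcal F_0)-\chi(\Omega^1_{V_t})$.

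Let $\rho\colon\tilde V\to V_0$ be the resolution given by $\tilde X$. Holomorphic $1$-forms on $X^*$ extend to $\tilde X$, because $\dim X=3$ \cite{SS}. Also $R^1\rho_*\O_{\tilde V}=0$, because $X$ is Cohen--Macaulay. The Leray spectral sequence and flatness give
\begin{align*}
\chi(\mathcal F_0)&=\chi(\Omega^1_{\tilde V})+h^1(\Omega^1_{\tilde X})-h^2(\Omega^1_{\tilde X}),\\
\chi(\O_{\tilde V})&=\chi(\O_{V_t})+h^2(\O_{\tilde X}).
\end{align*}
Every compact complex threefold $M$ satisfies $\chi(\Omega^1_M)=\chi(\O_M)-\chi(M)/2$. We apply this to $\tilde V$ and $V_t$. Since $\chi(V_t)-\chi(\tilde V)=\chi(X_t)-\chi(\tilde X)$, the formula follows.
\end{proof}

The lower bound comes from the Chern classes of line bundles on $\X^*$.

\begin{proposition}\label{prop:b2}
We have $\Pic(\X^*)\cong H^2(X_t,\mathbb Z)$, and the composite
\[
\Pic(\X^*)\otimes\C\xrightarrow{d\log}\mathcal H_\X\xrightarrow{\iota}\mathcal H/t\mathcal H
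\]
is injective. Hence $\beta\ge b_2(X_t)$.
\end{proposition}

\begin{proof}
The link $M$ of $\X$ is a $7$-manifold with an open book whose page is $X_t$. The complement of a closed page retracts to another page, and $X_t$ has no homology above degree $3$. By duality, $H^i(M,X_t)=0$ for $i\le3$ and $H^2(X_t,\partial X_t)=0$. With \eqref{eq:vanish} and the exponential sequence, this gives
\begin{equation}\label{eq:pic}
\Pic(\X^*)\cong H^2(\X^*,\mathbb Z)\cong H^2(X_t,\mathbb Z)\hookrightarrow H^2(X^*,\mathbb Z).
\end{equation}
Let $c$ be in the kernel of the composite. By \eqref{eq:pic}, it suffices to show that its class in $H^2(X^*,\C)$ is zero.

After shrinking, the only singularities of $f$ on $X^*$ are double points, triple points and curves of cross-caps. The double point divisor $D\subset X^*$ then has normal crossings, and its normalisation is the smooth surface $D^2\subset X^*\times X^*$. Since $\iota(d\log c)$ is divisible by $t$, it restricts to zero in $H^1(\C^4\setminus\{0\},L^2)$. By Proposition \ref{prop:corank1}, there is therefore an alternating holomorphic function $\varphi$ on $D^2$ such that
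\[
d\log c=\delta(\varphi)\quad\text{in }H^1(X^*,\Omega^1_X).
\]
Here $\delta$ is the connecting map of the residue sequence of $D$. We choose its sign so that it sends the constant $1$ on a divisor to the class of that divisor. On each component $D^2_k$ of $D^2$, the function $\varphi$ has a limit $\varphi_k$ at the origin, by Hartogs' theorem. Let $D_k\subset X^*$ be the image of $D^2_k$.

\emph{Step 1: $\sum_k\varphi_k[D_k]=0$ in $H^2(X^*,\C)$.} Let $X_i$ and $X_j$ be branches of $X$. The germ $X_i\times_{\C^4}X_j$ is cut out by four equations in an irreducible germ of dimension six. By Grothendieck's connectedness theorem \cite[XIII]{SGA2}, it stays connected when the origin is removed.

If $i\ne j$, it thus gives a single component $D^2_k$. The divisor $D_k$ is principal, being defined on $X_i$ by the equation of $f(X_j)$. If $i=j$, the punctured germ is the union of the diagonal and some of the disjoint surfaces $D^2_k$. Each of these must meet the diagonal, and does so along a curve on which $\varphi$ vanishes. So $\varphi_k=0$. This completes Step 1.

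\emph{Step 2: $c=\sum_k\varphi_k[D_k]$ in $H^2(X^*,\C)$.} Let $\tilde X\to X$ be a projective good resolution with exceptional divisor $E=\bigcup E_i$ over $S$. Let $\tilde D=\bigcup\tilde D_k$ be the strict transform of $D$. Line bundles on $X^*$ extend to coherent sheaves on $X$, since $\dim X=3$ \cite{ST}. Hence $c|_{X^*}$ extends to some $\tilde c\in\Pic(\tilde X)\otimes\C$.

The function $\varphi$ is weakly holomorphic on $\tilde D$, so it is locally the residue of logarithmic $1$-forms $\alpha_a$ along $\tilde D$ \cite[\S2]{Saito}. Their differences define a class $\tilde\delta\in H^1(\tilde X,\Omega^1)$ which extends $\delta(\varphi)$. The group $H^1_E(\Omega^1(\log E))$ is dual to $H^2(\tilde X,\Omega^2(\log E)(-E))$, which is zero by Steenbrink's vanishing theorem \cite{Steenbrink}. Therefore $d\log\tilde c-\tilde\delta$ vanishes in $H^1(\tilde X,\Omega^1(\log E))$. It is thus a linear combination $\sum b_i[E_i]$.

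Let $C\subset E_i$ be a smooth compact curve not contained in $\tilde D$. The degree of $\tilde\delta$ on $C$ is the sum of the residues of the forms $\alpha_a|_C$ at the points of $C\cap\tilde D$. Each residue is an integral over a small circle, so it can be computed as a limit after moving $C$ locally to a disc transverse to $\tilde D$. The degree is therefore $\sum_k\varphi_k\,\tilde D_k\cdot C$. It follows that
\[
\gamma=\tilde c-\textstyle\sum_k\varphi_k[\tilde D_k]-\sum_ib_i[E_i]\in H^2(\tilde X,\C)=H^2(E,\C)
\]
has degree zero on all such curves. By the Hodge index theorem, $\gamma$ restricts to zero on every $E_i$, so it lies in the weight subspace $W_1H^2(E)$. But the Chern classes of line bundles on the projective variety $E$ span a Hodge substructure which is pure of weight two. Hence $\gamma=0$. Restricting to $X^*$ completes Step 2, and the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
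Recall that $\beta=\dim\mathcal H/t\mathcal H$. Part (1) follows from Propositions \ref{prop:sequence}, \ref{prop:nu} and \ref{prop:b2}.

For part (2), we have to check that $\omega^2_\X$ is Cohen--Macaulay on each branch. This is clear in the Gorenstein case. If $X\subset\C^5$, then $\X$ has codimension two in $\C^6$. By the Hilbert--Burch theorem, $\omega_\X$ is the cokernel of a map $\O_6^{k+1}\to\O_6^k$. Its symmetric square over $\O_6$ has a free resolution of length two \cite[Theorem A2.10]{Eisenbud}. It is thus a maximal Cohen--Macaulay $\O_\X$-module, and so it equals $\omega_\X^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
In (1) and (2) we have $\beta=\dim\mathcal H_\X/t\mathcal H_\X$, and we may work on one branch. Let $I$ be the ideal of $\X$ in $\C^m\times\C$. The relative conormal sequence and \eqref{eq:vanish} give
\[
\mathcal H_\X\cong H^2(\X^*,I/I^2)=H^3_{\{0\}}(I/I^2).
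\]
This is zero if $I/I^2$ is Cohen--Macaulay. That holds for complete intersections, and for reduced Gorenstein germs of codimension three by \cite{Herzog}. This proves (1).

For (2), take $m=5$, write $R=\O_6$, and let $0\to R^k\to R^{k+1}\to I\to0$ be a resolution. The complex
\[
0\to\Lambda^2R^k\to R^k\otimes R^{k+1}\to S^2R^{k+1}\to I^2\to0
\]
is exact away from the origin, where $I$ is locally a complete intersection. By the acyclicity lemma it is exact. Hence the dual of $\mathcal H_\X$ is
\[
\Ext^3_R(I/I^2,R)\cong\Ext^2_R(I^2,R)\cong\Lambda^2_R\,\omega_\X.
\]
Reducing modulo $t$ gives $\beta=\dim\Lambda^2\omega_X$. This is zero exactly when $\omega_X$ is cyclic, which in codimension two means that $X$ is a complete intersection.

The first assertion of (3) follows from $K(g)=0$ and $\beta\ge b_2(X_t)$. If $b_2(X_t)=0$, then $\Pic(\X^*)$ is finite by \eqref{eq:pic}. A power of the canonical bundle is then trivial on $\X^*$, and so also on $X^*$. Thus $X$ is $\Q$-Gorenstein.
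\end{proof}

\begin{example}
Let $G=xz^2+tzw+yw^2$. This is the Perazzo cubic, the classical example of a form with vanishing Hessian. The hypersurface $Y_t$ has double points along $z=w=0$, and cross-caps at the smooth points of the conic $t^2=4xy$ in that plane. The normalisation of $\Y$ is
\[
\X=\left\{\operatorname{rank}\begin{pmatrix}z&s&-y\\w&x&s+t\end{pmatrix}\le1\right\}\subset\C^6,
\]
so $X\subset\C^5$ is the cone over a cubic scroll and $G$ defines a stabilisation. All critical points of $g_t$ satisfy $z=w=0$, and hence $\mu_I=0$. On the other hand $\Lambda^2\omega_X=\C$, so $\codimAe=1$. Thus even the weak form of the conjecture, that $\mu_I=0$ implies stability, which is proved in \cite{GN} for smooth sources, fails for this determinantal source.
\end{example}

\begin{example}
The Gorenstein condition does not remove the defect. Let $X\subset\C^7$ be the cone over the del Pezzo surface $\Delta$ of degree six. This surface is a hyperplane section both of $V=\PP^1\times\PP^1\times\PP^1$ and of $V=\PP(T_{\PP^2})$. The cone over $V$ is a smoothing of $X$ with Milnor fibre $V\setminus\Delta$, of Euler characteristic $2$ and $0$, respectively. A general projection of $V$ to $\PP^4$ gives a stabilisation of a general linear projection $f\colon X\to\C^4$. For the blow-up $\tilde X$ of the vertex we have $\chi(\tilde X)=6$. Bott vanishing on the toric surface $\Delta$ gives $h^1(\Omega^1_{\tilde X})=4$ and $h^2(\Omega^1_{\tilde X})=h^2(\O_{\tilde X})=0$. By Theorem \ref{thm:main}, $\codimAe(\X,f)-\mu_I(\X,f)$ equals $2$ for the first smoothing and $1$ for the second. In both cases this is $b_2(X_t)$.
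\end{example}

\end{document}
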